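# Frobenius splitting of moduli spaces of bundles on an arbitrary curve

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mehta and Ramadas proved that moduli spaces of rank two parabolic bundles on a generic curve of characteristic $p\ge5$ are Frobenius split. They conjectured that, with fixed determinant, this holds on every smooth curve. We prove the conjecture, and its analogue for every simple simply connected group when $p$ exceeds twice the Coxeter number. For vector bundles we deduce global $F$-regularity and the Verlinde formula on every curve.

## 1. Introduction

Let $C$ be a smooth connected projective curve over an algebraically closed field $k$ of characteristic $p$. A scheme is *$F$-split* if $\mathcal O\to F_*\mathcal O$ splits. A normal variety is *globally $F$-regular* if, for every effective divisor $\Delta$, some map $\mathcal O\to F^n_*\mathcal O(\Delta)$ splits.

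The following was known for moduli spaces of semistable parabolic bundles.

* Mehta and Ramadas [MR] proved $F$-splitting in rank two for $p\ge5$ and *generic* $C$. They conjectured it for every $C$ when the determinant is fixed (see also the introduction of [SZ1]).
* Sun and Zhou [SZ2] proved $F$-splitting in rank $n$ for $p>3n$, *generic* $C$ and *generic* marked points.
* For a fixed curve of characteristic zero, Sun and Zhou [SZ1] proved global $F$-regularity after reduction modulo sufficiently large primes. They proposed that it should hold on every curve. See [WW] for the symplectic and orthogonal groups.

We remove the genericity assumptions, with a bound on $p$ depending only on the group.

**Theorem A.** *Let $G$ be simple and simply connected with Coxeter number $h$, and let $p>2h$. Let $\mathfrak U$ be a quasi-compact open substack of the stack of $G$-bundles on $C$ with parabolic reductions at a finite, possibly empty, set $D_0$. If $q:\mathfrak U\to M$ is a morphism to a scheme with $q_*\mathcal O=\mathcal O$, then $M$ is $F$-split. In particular, moduli spaces of semistable parabolic $G$-bundles are $F$-split.*

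**Theorem B.** *Let $n\geq2$ and $p>2n$. Let $M$ be a nonempty moduli space of semistable parabolic bundles on $C$ of rank $n$ and fixed determinant, with any degree, marked points and weights. Then $M$ is globally $F$-regular. In particular it is $F$-split, and nef line bundles on it have no higher cohomology. If $M$ has a stable point, the spaces of sections of its theta line bundles have the same dimension as in characteristic zero, given by the Verlinde formula.*

For $n=2$ the bound is $p\ge5$, the range considered in [MR]. We make no claim for $p\le 2h$.

**Method.** Our use of an integral model parallels Lourenço's work on affine Grassmannians over the integers [L]. One extends a construction from characteristic zero to an integral base, controls it through torsion-free modules of higher-order differential operators on the affine Grassmannian [L, §4.3], and exploits the inseparable structure of the special fibre. In [L] that fibre is a pseudo-reductive group. Here we extend the Beilinson–Drinfeld quantization of the Hitchin system. Its special fibre acts linearly on Frobenius direct images, through the scheme of opers with nilpotent $p$-curvature. A reduced point of this scheme gives an endomorphism of nonzero trace, and hence a splitting. We create such a point on any curve by adding pairs of apparent singularities.

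The relation between the quantized Hitchin system and $p$-curvature goes back to Bezrukavnikov–Travkin [BT]. The reduced points we need are analogues of Mochizuki's ordinary indigenous bundles [Mo]. Section 5 adapts the "bubbling" of branched projective structures, and Lemma 6.1 is an analogue of Rauch's variational formula.

Throughout, $p>2h$, $\Lambda=W(k)$, and $\Omega$ is the canonical bundle of $C$.

## 2. Opers

Let $\check{\mathfrak g}$ be the Langlands dual Lie algebra and $\rho$ the half-sum of the positive roots of $G$. Fix a principal triple $(e,2\rho,f)$ in $\check{\mathfrak g}$, with corresponding Borel subalgebra $\mathfrak b\supset\mathfrak n\ni e$. Over $\mathbb Z_{(p)}$ we have
$$\check{\mathfrak g}=\bigoplus_{j=1}^r\operatorname{Sym}^{2m_j},\qquad 1=m_1<m_2\le\dots\le m_r=h-1,$$
with highest vectors $e_1=e,e_2,\dots,e_r$. Put $N=\sum m_j=\dim\mathfrak n$. Let $P_j$ be the invariant polynomial of degree $m_j+1$ with $P_j(f+\sum c_ie_i)=c_j$.

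In a local coordinate an *oper* has the form
$$\nabla=\partial_z+f+\sum_jv_j(z)e_j .$$
Here $v_1$ transforms as a projective connection, and $v_j$ for $j>1$ as a section of $\Omega^{m_j+1}$. The oper is *principal* if $v_j=0$ for $j>1$.

For disjoint finite sets $D,E$, let $\operatorname{Op}(D,E)$ consist of the opers on $C\setminus(D\cup E)$ such that
$$v_1=-\tfrac1{4z^2}+O(z^{-1})\ \text{ on }D,\qquad v_1=\tfrac3{4z^2}+O(z^{-1})\ \text{ on }E,$$
and $v_j=O(z^{-m_j})$ on $D\cup E$ for $j>1$. When $\deg\Omega(D)>0$, this is an affine space under $\bigoplus_jH^0(\Omega^{m_j+1}(m_jD+m_jE))$.

### The $p$-curvature

In characteristic $p$ put $\psi=\nabla^p$ and $\pi_j=P_j(\psi)$. Then $\pi_j$ is a differential polynomial in the $v_i$. It is horizontal, so it is an $(m_j+1)$-differential on the Frobenius twist of $C$.

**Lemma 2.1.** (a) *Choose values $v_j(\zeta)$ that form affine coordinates on $\operatorname{Op}(D,E)$. The coordinate ring is free over the polynomial ring in the corresponding $\pi_j(\zeta)$, with basis the monomials having all exponents $<p$.*

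(b) *At a principal oper with $\psi$ nonzero and nilpotent, the derivative of $\pi_j$ in a direction $(Q_i)$ is $\partial_z^{p-1}(\psi_f^{m_j}Q_j)$, where $\psi_f$ is the $f$-component of $\psi$.*

*Proof.* (a) The polynomial $\pi_j$ is homogeneous of weight $p(m_j+1)$ when $\partial^nv_i$ has weight $m_i+1+n$. For constant $v_i$ it equals $v_j^p$. So, if every $\partial^nv_i$ is given degree $m_i+1$, then $\pi_j=v_j^p+{}$terms of lower degree. This gives (a).

(b) The variation of $\nabla^p$ is $(\operatorname{ad}\nabla)^{p-1}(\sum Q_ie_i)$, and $dP_j|_\psi$ is horizontal. Hence the derivative is $\partial^{p-1}\big(dP_j|_\psi(\sum Q_ie_i)\big)$. A nonzero horizontal section of $\mathfrak{sl}_2$ has nonzero $f$-component. Thus $\psi$ is generically conjugate to $\psi_ff$ by some $\exp(\lambda e)$, which fixes every $e_i$. Finally, $dP_j|_{\psi_ff}(e_i)=\delta_{ij}\psi_f^{m_j}$. ∎

### Integral equations for apparent singularities

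At a point $z=0$ of $E$, gauging by $z^{-\rho}$ and then by $\exp(-e/2z^2)$ gives
$$\partial+zf+\sum_jz^{-m_j}\big(v_j-\delta_{j1}\tfrac3{4z^2}\big)e_j. \tag{1}$$
Give a term $z^nx$ of the connection, with $x$ of height $i$, the weight $n+1+2i$. Then $zf$ has weight zero and all other terms have positive weight.

A term of positive weight with $n\le-2$ satisfies $0<|n+1|<2h$. It is removed by the gauge transformation $\exp(z^{n+1}x/(n+1))$. This creates only terms of larger weight, or of the same weight and smaller height. Proceeding by increasing weight and decreasing height, we reach after finitely many steps
$$\partial+zf+\mathfrak r/z+\mathfrak b[[z]],\qquad \mathfrak r\in\mathfrak n .$$
The $N$ components of $\mathfrak r$ are polynomials over $\mathbb Z_{(p)}$ in the Laurent coefficients of the $v_j$. In characteristic zero, $\mathfrak r=0$ if and only if the monodromy is trivial.

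Now let $\mathcal P$ be a $\mathbb P^1$-bundle with a connection, logarithmic along $D$ with nilpotent residues. Let $s$ be a section with normal bundle $N_s$. Suppose that the divisor of $\nabla s\in H^0(\Omega(D)\otimes N_s)$ is $E$. Then $s$ defines a principal oper $\sigma_s$.

For $m=m_j$, let $\mathcal V$ be the flat bundle associated with $\mathcal P$ and $\operatorname{Sym}^{2m}$. It has a nondegenerate horizontal pairing. The section $s$ defines the osculating filtration
$$\mathcal V_0\subset\dots\subset\mathcal V_{2m},\qquad \operatorname{rk}\mathcal V_i=i+1,\qquad \mathcal V_i^\perp=\mathcal V_{2m-1-i}.$$
We have $\mathcal V_0=\Omega(D-E)^m$. Thus $Q\in H^0(\Omega^{m+1}(mD+mE))$ defines a $\mathcal V_0$-valued form $\alpha_Q$. It is regular outside $E$, including on $D$. For $x\in E$, let $c_x\in\Omega_x$ be the leading coefficient of $Q$, so that $Q=(c_xz^{-m}+\cdots)dz^{m+1}$.

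**Lemma 2.2.** *The oper $\sigma_s$ lies in $\operatorname{Op}(D,E)$ and satisfies $\mathfrak r=0$. The linearized equations at $\sigma_s$ decouple in $j$. If $Q$ solves the $j$-th block at $x\in E$, then formally at $x$*
$$\alpha_Q=\nabla A_x+\beta, \tag{2}$$
*with $A_x$ meromorphic in $\mathcal V_{m-1}$ and $\beta$ regular in $\mathcal V_m\otimes\Omega$. In a frame where $\nabla=\partial+zf+\mathfrak b[[z]]$, put $\varepsilon_i=(\operatorname{ad}f)^ie_j$ and $c'=c_x/(2m-1)!!$. Then*
$$A_x\equiv(-c'/z+O(1))\,\varepsilon_{m-1}\bmod\mathcal V_{m-2},\qquad \beta\equiv(c'+O(z))\,\varepsilon_m\,dz\bmod\mathcal V_{m-1}.$$

*Proof.* In a regular frame adapted to $s$, the connection is $\partial+zf+2\lambda(z)\rho+\mu(z)e$. The transformation $\exp(-\lambda e/z)$ puts it in the form (1). The algorithm then has a single step, $\exp(\lambda(0)e/z)$. The composite is regular, so $\mathfrak r=0$ and the final frame is a regular frame of $\mathcal P$.

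The linearized algorithm involves only brackets with the principal $\mathfrak{sl}_2$. It therefore respects the summands of $\check{\mathfrak g}$, and it gives (2). The part of weight one reads
$$c_xz^{-2m}\varepsilon_0=(\partial+z\operatorname{ad}f)\sum_{i<m}\lambda_iz^{1-2m+2i}\varepsilon_i+\beta_0\varepsilon_m .$$
Solving successively gives $\lambda_{m-1}=-c'$ and $\beta_0=c'$. ∎

### The model bubble

The map $w=u+1/u$ is a section of the trivial flat $\mathbb P^1$-bundle, branched at $u=\pm1$. Its oper has $v_1=3/(u^2-1)^2$. Consider the opers
$$v_j=\frac{3\delta_{j1}}{(u^2-1)^2}+\frac{b_j(u)}{(u^2-1)^{m_j}}+\tilde g_j(u), \tag{3}$$
where $b_j$ is a polynomial of degree $<2m_j$ and $\tilde g_j$ is regular at $\pm1$.

**Lemma 2.3.** *Over $k$, at $b=\tilde g=0$, the $2N$ equations $\mathfrak r=0$ at $u=\pm1$ have invertible Jacobian in the $2N$ coefficients of $b$. The linearized solution with $\delta\tilde g_j=1$ satisfies $\delta b_j(\pm1)=(-1)^m\binom{2m}m$, where $m=m_j$.*

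*Proof.* Let $Q$ be a linearized solution with $\delta\tilde g_j$ constant. Put $\eta=Q\,(w')^{-m}du$ and $\iota(u)=1/u$. Pairing (2) with horizontal sections gives $\operatorname{Res}_{\pm1}(w^i\eta)=0$ for $0\le i\le2m$. Since $\eta$ has poles of order at most $2m$ there, $\eta+\iota^*\eta$ is regular at $\pm1$. Also $\eta$ vanishes to order at least $2m$ at $u=0$.

Suppose $\delta\tilde g_j=0$ and $\delta b_j\ne0$. The order of $\eta$ at infinity is $2m-2-\deg\delta b_j$, which lies between $-1$ and $2m-2$. So $\eta+\iota^*\eta$ comes from a form on the $w$-line with at most one simple pole, and is zero. Then $\eta=-\iota^*\eta$ has order at least $2m$ at infinity, a contradiction. This proves invertibility. It also shows that regularity of $\eta+\iota^*\eta$ at $\pm1$ determines $\delta b_j$.

For $\delta\tilde g_j=1$, put $\nu=u-1/u$, and let $[\ ]_+$ denote the part with positive powers of $u$. The form $\eta=[\nu^{2m+1}]_+\,\nu^{-2m-1}dw$ satisfies $\eta+\iota^*\eta=dw$. It corresponds to
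$$Q=(u^2-1)^{-m}\sum_{i=0}^m(-1)^i\binom{2m+1}iu^{2m-2i},$$
which is therefore the solution. At $u=\pm1$ the sum equals $(-1)^m\binom{2m}m$. ∎

## 3. The quantized Hitchin system over $\Lambda$

Let $\mathfrak B_D$ be the smooth connected stack of $G$-bundles with Borel reductions on $D$. Let $X=X_D$ be the open Deligne–Mumford substack of objects without infinitesimal automorphisms.

Lift $(C,D)$ to $\Lambda$. The central extension of the loop group and the square root $\omega^{1/2}$ of the canonical bundle of $\mathfrak B_D$ exist over $\Lambda$; see [Fa] and [L, §4.3]. Let $V$ be the Weyl module of highest weight $\rho$. For points $E$ outside $D$, which may vary and collide, put
$$\mathcal W=\omega^{1/2}\otimes\bigotimes_{x\in E}V_x .$$
Here $V_x$ is associated with the universal bundle at $x$. All differential operators below are crystalline, that is, without divided powers.

Let $\mathrm{Vac}=U(z^{-1}\mathfrak g[z^{-1}])$ be the vacuum module at the critical level. It is the module of twisted differential operators at the origin of the affine Grassmannian. Write $\xi_{-n}=\xi z^{-n}$.

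An invariant vector $S\in\mathrm{Vac}^{G[[z]]}$, inserted at a point $\zeta\notin D\cup E$ with a local coordinate, defines a differential operator $S(\zeta)$ on $\mathcal W$ through the infinitesimal action of the loop group. This construction is defined over $\Lambda$ and commutes with base change. We use the following results in **characteristic zero**.

**(Q1)** (Feigin–Frenkel; see [Fr1].) The algebra $\mathrm{Vac}^{G[[z]]}$ is the polynomial algebra in the Taylor coefficients of the $v_j$. The Harish-Chandra projection $\mathrm{HC}$ to $U(z^{-1}\mathfrak h[z^{-1}])$ is pullback along the Miura map $\chi\mapsto\partial+f+\chi(z)$, up to a sign convention for $\chi$.

**(Q2)** ([BD, §§2.8, 3.3], [Zh, §1], [FG, §1 and Theorem 1].) The operators $S(\zeta)$ commute and define an oper with operator coefficients. Its symbols are the Hitchin Hamiltonians. Suppose the points of $E$ are distinct. The expansion of this oper at a marked point is then given by the action of the affine centre on the module inserted there. This module is the Verma module of weight $-\rho$ on $D$, and the module induced from $V$ on $E$. Consequently the oper lies in $\operatorname{Op}(D,E)$ and satisfies the equations of trivial monodromy on $E$.

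**(Q3)** (Ward identity and Gaudin model; [FFR], [Fr2].) Suppose two points of $E$ are $z=\pm t$ in a formal disc on which the bundle is trivialized. Then $S(\zeta)$ is obtained from $S$ by the substitution
$$\xi_{-n}\mapsto\xi_{-n}(\zeta)-\frac{\xi^{(1)}}{(t-\zeta)^n}-\frac{\xi^{(2)}}{(-t-\zeta)^n}.$$
Here $\xi_{-n}(\zeta)$ is regular in $\zeta$, and $\xi^{(1)},\xi^{(2)}$ act on $V\otimes V$. Omitting the first term gives the Gaudin oper on $\mathbb P^1$. On the isotypic component of highest weight $\lambda$, it has a regular singularity at infinity. Its coefficient of $\zeta^{-m_j-1}$ there is $P_j(\pm(\lambda+\rho))-P_j(\rho)$, with a fixed sign. For $\lambda=0$ it is regular at infinity.

The next lemma is close to results on the modular centre in [ATV] and [DL].

**Lemma 3.1.** *The map $\mathrm{HC}$ is injective on $\mathrm{Vac}_k^{G[[z]]}$. Under (Q1), polynomials with coefficients in $\Lambda$ correspond to vectors in $\mathrm{Vac}_\Lambda$.*

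*Proof.* Identify $\mathfrak g$ with $\mathfrak g^*$. The symbol of a nonzero invariant vector is a nonzero invariant function on $\mathfrak g[[z]]$. The map $G\times\mathfrak h^{\rm reg}\to\mathfrak g$ is smooth, hence dominant on jets of every order. So the symbol has nonzero restriction to $\mathfrak h[[z]]$. This restriction is the leading term of the image under $\mathrm{HC}$.

The Miura map is defined over $\Lambda$. Thus the vector $S$ attached to an integral polynomial has integral image under $\mathrm{HC}$. If $S$ were not integral, some $p^nS$ with $n>0$ would reduce to a nonzero invariant vector killed by $\mathrm{HC}$. ∎

On a smooth variety $U$ of characteristic $p$, differential operators on a vector bundle form an Azumaya algebra over $T^*U^{(1)}$. Its restriction to the zero section is the endomorphism algebra of the Frobenius direct image of the bundle [BMR, §2].

**Proposition 3.2.** *The operator-valued oper is defined over $\Lambda$, with commuting coefficients and the same pole bounds, also when points of $E$ collide. Where the points are distinct, it lies in $\operatorname{Op}(D,E)$ and satisfies $\mathfrak r=0$.*

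*In characteristic $p$, the operator $\pi_j(\zeta)$ is central. It is the Hitchin Hamiltonian $P_j(\varphi(\zeta))$, viewed as a function on $T^*X^{(1)}$. In particular it acts by zero on sections of $\mathcal W$.*

*Proof.* The operators are integral by Lemma 3.1. Operators of bounded order form a vector bundle, and the universal parameter spaces are smooth over $\Lambda$. So the identities and pole bounds of (Q2) extend from characteristic zero.

The affine Lie algebra over $k$ is restricted, and the level lies in $\mathbb F_p$. The elements $x^p-x^{[p]}$ are central and depend equivariantly and $p$-semilinearly on $x$. For $x\in\mathfrak g[[z]]$ they kill the vacuum vector.

View $P_j$ as an element of $\operatorname{Sym}(\mathfrak g)^G$ by Chevalley restriction. Substituting $\xi\mapsto\xi_{-1}^p-(\xi^{[p]})_{-p}$ in it therefore gives an invariant vector. Its Harish-Chandra image is
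$$P_j(\chi^p+\partial^{p-1}\chi)(0).$$
This is also the Miura pullback of $\pi_j(0)$, since the $p$-curvature of $\partial+f+\chi$ is triangular with diagonal part $\chi^p+\partial^{p-1}\chi$. By Lemma 3.1, the vector is the one attached to $\pi_j(0)$.

The action of the loop algebra is restricted. Hence $x^p-x^{[p]}$ acts as the central operator attached to the vector field of $x$. For $x=\xi_{-1}$ inserted at $\zeta$, this vector field has symbol $\langle\xi,\varphi(\zeta)\rangle$, where $\varphi$ is the Higgs field. ∎

**Lemma 3.3.** *Suppose two points of $E$ are $z=\pm t$, and write $t^{m_j+1}v_j(tu)$ in the form (3). The coefficients of the $b_j$ are regular at $t=0$, where they become constant $G$-endomorphisms of $V\otimes V$. There is a decomposition $V\otimes V=\ell\oplus V'$ over $\Lambda$, with $\ell$ trivial of rank one, such that at $t=0$:*

1. *these coefficients vanish on $\ell$ and have no common kernel on $V'_k$;*
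2. *on the summand defined by $\ell$, the oper is the one obtained by omitting the two points.*

*Proof.* The vector attached to $v_j(0)$ has weight $m_j+1$ when $\xi_{-n}$ has weight $n$. By (Q3), the rescaled oper is regular in $t$ and reduces to the Gaudin oper at $t=0$. These are statements about Taylor coefficients of integral operators, so they hold over $\Lambda$.

On the invariant line, regularity at infinity gives $b_j/(u^2-1)^{m_j}=O(u^{-2m_j-2})$. Hence $b_j=0$ there.

On the component of highest weight $\lambda$, the coefficient of $u^{m_j-1}$ in $b_j$ is $P_j(\pm(\lambda+\rho))-P_j(\rho)$. Suppose all these vanish modulo $p$. Then $\lambda+\rho-w\rho=p\mu$ for a Weyl group element $w$ and a weight $\mu$. The left side lies in the root lattice, so $\mu$ does too. For every coroot,
$$|\langle p\mu,\alpha^\vee\rangle|\le4h-4<2p .$$
So $\mu$ is minuscule or zero. Since it lies in the root lattice, $\mu=0$, and then $\lambda=0$.

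The trivial representation occurs once in $V\otimes V$ in characteristic zero. The decomposition into generalized eigenspaces over $\Lambda$ now gives (1). Assertion (2) follows from (Q3), because $\xi^{(1)}+\xi^{(2)}$ kills $\ell$. ∎

## 4. The system without apparent singularities

**Lemma 4.1.** *Every finite subset of $C$ is contained in a finite set $D$ with the following property. There is a $\mathbb P^1$-bundle $\mathcal P$ with a connection, logarithmic along $D$ with nilpotent residues, whose logarithmic $p$-curvature is nilpotent and nowhere zero. Moreover, $\mathcal P$ has a section $s_0$ with $\nabla s_0$ nowhere zero.*

*Proof.* For $(\mathbb P^1,\{0,1,\infty\})$ take the Legendre projective connection. The logarithmic $p$-curvature $\psi$ equals minus the residue on $D$. So its determinant is a section of the Frobenius twist of $\Omega^2(D)$, and vanishes. The component $\psi_f$ is a nonzero section of $\Omega(D)^{p-1}$, which has degree $p-1$. A zero of the horizontal section $\psi$ outside $D$ would have order at least $p$. Hence there is none.

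Next let $k=\overline{\mathbb F}_p$. We use Saïdi's argument for the tame Belyi theorem. There is a tame cover $C\to\mathbb P^1$ [Fu, Proposition 8.1]. Its branch points and the images of the given points lie in some $\mathbb P^1(\mathbb F_q)$. Composing with $x\mapsto x^{q-1}$ gives a tame cover branched only over $0,1,\infty$. Let $D$ be the preimage of these three points. The cover is logarithmically étale, so the Legendre connection pulls back as required.

For general $k$, we may assume that the given pointed curve is hyperbolic. Triples $(\mathcal P,\nabla,s_0)$ with nilpotent $p$-curvature form a stack finite and flat over the moduli stack of pointed curves [Mo, Chapter II, Theorem 2.3]. Nowhere vanishing of $\psi$ is an open condition, and forgetting marked points is smooth. So the pointed curves for which the lemma holds form an open subset of the moduli stack over $\mathbb F_p$. This subset contains all $\overline{\mathbb F}_p$-points, so it is everything. ∎

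**Lemma 4.2.** *If $|D|$ is large enough, $X$ is nonempty and the Hitchin map $T^*X\to\bigoplus_jH^0(\Omega^{m_j+1}(m_jD))$ is generically smooth.*

*Proof.* Choose Borel subalgebras $\mathfrak b_i$ of $\mathfrak g$ whose nilradicals $\mathfrak n_i$ span $\mathfrak g$. Then $\bigcap\mathfrak b_i=0$. Write $D=\bigsqcup D_i$ with $|D_i|\ge2$. The trivial bundle with flag $\mathfrak b_i$ on $D_i$ is a point of $X$.

Each $\Omega(D_i)$ is globally generated, and the nonregular elements have codimension three in $\mathfrak g$. So a general $\varphi\in\sum\mathfrak n_i\otimes H^0(\Omega(D_i))$ is everywhere regular, with regular nilpotent residues.

Let $\mathfrak g_{\rm par}\supset\mathfrak g_{\rm nil}$ be the sheaves of sections with values in $\mathfrak b_i$, respectively $\mathfrak n_i$, on $D_i$. The sequence
$$\mathfrak g_{\rm par}\xrightarrow{\operatorname{ad}\varphi}\mathfrak g_{\rm nil}\otimes\Omega(D)\xrightarrow{dP}\bigoplus_j\Omega^{m_j+1}(m_jD)\to0$$
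is exact. Outside $D$ this is Kostant's theorem. On $D_i$, use $[\operatorname{Res}\varphi,\mathfrak b_i]=\mathfrak n_i$ to reduce to the same theorem on $z\mathfrak g[[z]]$.

Lift a global section of the last sheaf on a cover by two affine opens. The difference of the lifts lies in the image of $\operatorname{ad}\varphi$. This defines a first-order deformation of the Higgs bundle with the prescribed image. ∎

Fix $D,\mathcal P,s_0$ as in these two lemmas, with $\deg\Omega(D)>0$, and put $\sigma_0=\sigma_{s_0}$. By Riemann–Roch, $d=\dim X$ equals $\dim\operatorname{Op}(D,\emptyset)$. Choose points $\zeta_i\notin D$, local coordinates and indices $j(i)$ such that
$$a_i=v_{j(i)}(\zeta_i)-v_{j(i)}(\zeta_i)|_{\sigma_0}\qquad(1\le i\le d)$$
are affine coordinates on $\operatorname{Op}(D,\emptyset)$. Put $\Pi_i=\pi_{j(i)}(\zeta_i)$. The $\Pi_i$ vanish at $\sigma_0$.

Fix a connected affine étale chart $U\to X$ and a point $o\in U(k)$. Let $\mathcal D$ be the ring of differential operators on $\omega^{1/2}|_U$, and $Z$ its centre. Let $(\hat Z,\mathfrak m)$ be the completion of $Z$ at the zero covector at $o$. Then
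$$\mathcal D\otimes_Z\hat Z=\operatorname{End}(\mathcal N),$$
where $\mathcal N$ is free of rank $p^d$ and $\mathcal N/\mathfrak m\mathcal N$ is the fibre of $F_*\omega^{1/2}$ at $o$. By Proposition 3.2, $k[a]$ acts on $\mathcal N$, and $\Pi_i$ acts as a Hitchin Hamiltonian $H_i\in\mathfrak m$. Let $\mathcal N_0$ be the summand on which the $a_i$ are topologically nilpotent.

**Lemma 4.3.** *Over $\operatorname{Frac}\hat Z$, the module $\mathcal N_0$ is free of rank one over $\hat Z[[a]]/(\Pi-H)$. The ring $k[[a]]$ acts faithfully on $\mathcal N_0$.*

*Proof.* By Lemma 4.2, the symbols of the $a_i$ have independent differentials. So their monomials with exponents $<p$ are independent over the $p$-th powers, which form $\operatorname{gr}Z$. The corresponding monomials in the $a_i$ are then independent over $Z$.

By Lemma 2.1(a), $k[a]\otimes_{k[\Pi]}\operatorname{Frac}Z$ embeds in the division algebra $\mathcal D\otimes\operatorname{Frac}Z$. It is thus a field of degree $p^d$, over which the division algebra has dimension $p^d$. After extension to $\operatorname{Frac}\hat Z$, the module $\mathcal N^{\oplus p^d}$ is therefore free of rank $p^d$. By Krull–Schmidt, $\mathcal N$ becomes free of rank one. Now pass to the factor at $a=0$.

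The map $k[[\Pi]]\to\hat Z$ is injective. Indeed, take a nonzero relation of least order. Since the $dH_i$ are independent, its partial derivatives are relations, so they vanish. It is then a $p$-th power, and its $p$-th root contradicts minimality. Since $k[[a]]$ is free over $k[[\Pi]]$, faithfulness follows. ∎

## 5. Adding bubbles

Put $R=k[[\tau]]$ and $K=k((\tau))$. Write $\mathcal P=\mathbb P(\mathcal E)$, the bundle of lines in $\mathcal E$, with $s_0$ given by a nowhere vanishing section of $\mathcal E$.

Choose disjoint finite sets $Y',Y''\subset C(k)$, avoiding $D$ and the $\zeta_i$, such that
$$|Y'|,\ |Y''|>\deg\Omega^h((h-1)D),\qquad H^1(\mathcal E(Y'-y))=0\ \text{ for }y\in Y'.$$
Put $Y=Y'\cup Y''$. Set $n_y=h$ on $Y'$ and $n_y=h+1$ on $Y''$.

Choose $s'\in H^0(\mathcal E(Y'))$ and $s''\in H^0(\mathcal E(Y))$ whose polar parts are transverse to $s_0$ at every point of $Y'$ and $Y''$, respectively. Consider the section of $\mathcal P_K$ given by
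$$s=s_0+\tau^{2h}s'+\tau^{2h+2}s''.$$

Near $y\in Y$, choose a frame in which the connection form vanishes at $y$. Choose a fibre coordinate $w$ such that $z=w\circ s_0$ is a coordinate centred at $y$. Rescale $z$ and $w$ by $\tau^{n_y}$. Modulo $\tau$, the connection becomes trivial and $s$ becomes $w=z+c/z$ with $c\ne0$.

So $\nabla s$ has two simple zeros near each $y$. Its degree is $2|Y|$, so there are no others. Let $E$ be this set of zeros. After translating $z$ by an element of $\tau R$, the two zeros near $y$ are $z=\pm t_y$, where $t_y$ has valuation $n_y$.

For any oper in $\operatorname{Op}(D,E)$, write near $y$, with $t=t_y$,
$$v_j=\frac{3\delta_{j1}t^2}{(z^2-t^2)^2}+\frac{\gamma_{y,j}(z)}{(z^2-t^2)^{m_j}}+g_{y,j}(z),\qquad\deg\gamma_{y,j}<2m_j ,$$
with $g_{y,j}$ regular. In the coordinate $u=z/t$ this is (3), where
$$\gamma_{y,j}(z)=t^{m_j-1}b_{y,j}(z/t),\qquad\tilde g_{y,j}(u)=t^{m_j+1}g_{y,j}(tu).$$
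The $a_i$, together with the coefficients $b$ of all the $b_{y,j}$, are affine coordinates on $\operatorname{Op}(D,E)$. The coordinates of $\sigma_s$ lie in $\tau R$. This is because $\sigma_s$ reduces to $\sigma_0$ away from $Y$, and to the model bubble after rescaling.

The scheme of sections of $\mathcal P$ is smooth at $s$, since $N_s$ is a quotient of $\mathcal E(Y)$ and so $H^1(N_s)=0$. The properties of $E$ and $\sigma_s$ just listed are open in the $\tau$-adic topology. Also $K$ has infinite transcendence degree over $k$. After a small perturbation we may therefore assume that **$s$ lies over a generic point of the $k$-scheme of sections**.

Since $H^1(\Omega^{m_j+1}(m_jD))=0$, the coefficients of $g_{y,j}$ are affine functions over $R$ of $a$ and of the coefficients of the $\gamma_{y',j}$. The coefficients of $\gamma_{y',j}$ are $t_{y'}^{-m_j}R$-multiples of those of $b_{y',j}$. Moreover
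$$(m_j+1)n_y-m_jn_{y'}\ge h-m_j\ge1 .$$
Thus $\tilde g_{y,j}$ is an affine function of $(a,b)$ with all coefficients in $\tau R$.

By Lemma 2.3 and the implicit function theorem, the equations $\mathfrak r=0$ on $E$, written in the coordinates $u\mp1$, give
$$R[[a,b]]/(\mathfrak r)=R[[a]]. \tag{4}$$
The oper $\sigma_s$ is an $R$-point of this formal family.

Now take $\mathcal W$ for this set $E$, and put $\mathcal S=\hat Z[[\tau]]$. Trivializing the universal bundle near $Y$, we obtain an action of the operator-valued oper on
$$\mathcal M=\mathcal N[[\tau]]\otimes V^{\otimes E}.$$
The quotient $\mathcal M/\mathfrak m\mathcal M$ is the fibre of $F_*\mathcal W$ at $o$, where $F$ is the relative Frobenius over $R$.

The operators $a$ and $\gamma$ are integral by Proposition 3.2, and the operators $b$ are integral by Lemma 3.3. Let $\mathcal M_0$ be the summand on which all $a$ and $b$ are topologically nilpotent.

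**Proposition 5.1.** *On the family (4), the coefficients of the $\gamma_{y,j}$ lie in $\tau R[[a]]$. Consequently the functions $\pi_{j(i)}(\zeta_i)$ are power series $\Pi_i^\tau\in R[[a]]$ that reduce to $\Pi_i$. Every element of $R[[a]]$ has the same trace on $\mathcal M_0/\mathfrak m\mathcal M_0$ as on the finite free $R$-algebra $R[[a]]/(\Pi^\tau)$.*

*Proof.* By Lemma 3.3, $\mathcal M_0/\tau\mathcal M_0=\mathcal N_0$, and $\gamma$ acts by zero on this quotient. By Proposition 3.2, $R[[a,b]]$ acts on $\mathcal M_0$ through (4).

A coefficient of $\gamma$ is a priori an element of $R[[a]][1/\tau]$. It acts on $\mathcal M_0$ by an operator divisible by $\tau$. Since $k[[a]]$ acts faithfully on $\mathcal N_0$, it lies in $\tau R[[a]]$. This proves the first two assertions.

Put $\Gamma=\mathcal S[[a]]/(\Pi^\tau-H)$. It is finite free over $\mathcal S$, because $\Pi$ is a system of parameters of $k[[a]]$. It acts on $\mathcal M_0$ by Proposition 3.2.

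Localize at the prime $(\tau)$ of $\mathcal S$. By Lemma 4.3, $\mathcal M_0$ and $\Gamma$ are then isomorphic modulo $\tau$. By Nakayama's lemma and equality of ranks, they are isomorphic over $\mathcal S_{(\tau)}$. So their traces agree in $\mathcal S$. Reduce modulo $\mathfrak m$. ∎

## 6. Transversality

Fix $m=m_j$, with $\mathcal V$ as in Section 2. View the logarithmic $p$-curvature of $\mathcal P$ locally as a section $\psi$ of $\operatorname{Sym}^2$. It acts on every fibre of $\mathcal V$ as a regular nilpotent. Its kernel is generated by the horizontal section $\psi^m$. We need two consequences.

**(E1)** *A rational $\mathcal V$-valued form $\alpha$ is $\nabla$-exact if and only if the Cartier operator kills $\langle\psi^m,\alpha\rangle$.*

Indeed, over the function field of the Frobenius twist, $\nabla$ has one-dimensional kernel, and hence one-dimensional cokernel. The stated functional is nonzero and kills exact forms.

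**(E2)** *If a regular form $\beta$ equals $\nabla B$ for a formal Laurent series $B$, then $\beta$ has a regular primitive. This holds also on $D$.*

Indeed, $\psi B$ is regular, because it is obtained from $\nabla B$ by applying $\nabla$ along logarithmic vector fields. Since $\psi$ has constant rank, $B=B_0+\lambda\psi^m$ with $B_0$ regular. Then $d\lambda$ is regular, so we may drop the polar part of $\lambda$.

**Lemma 6.1.** *Suppose $Q\in H^0(C_K,\Omega^{m+1}(mD+mE))$ solves the linearized equations $\mathfrak r=0$ at $\sigma_s$, and $\alpha_Q$ is $\nabla$-exact. Then there is $\Theta\in H^0(C_K,\Omega^2(D))$ with $\Theta(x)=c_x^2$ for all $x\in E$.*

*Proof.* By Serre duality it suffices to show
$$\sum_{x\in E}\operatorname{Res}_x(c_x^2\,\xi)=0\quad\text{for all }\xi\in H^0(\Omega^{-1}(E-D)). \tag{5}$$

Let $L\subset K$ be the field of definition of $s$ and of the points of $E$. The hypotheses are linear conditions on $Q$ defined over $L$. So it suffices to prove (5) over $L$.

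By genericity, $L$ is finite separable over the function field of the scheme of sections. Therefore every $\xi$ has the form $\delta s/\nabla s$ for a $k$-derivation $\delta$ of $L$. This derivation commutes with $\nabla$, since $(\mathcal V,\nabla)$ is defined over $k$. It maps $\mathcal V_i$ into $\mathcal V_{i+1}$, and acts on the graded pieces through $\delta s$.

Write $\alpha=\alpha_Q=\nabla A$. We compute the residues of the rational form $\langle A,\delta\alpha\rangle$. As $\delta\alpha=\nabla\delta A$ is exact, adding a horizontal Laurent series to $A$ does not change a residue.

Outside $E$, both $\alpha$ and $\delta\alpha$ are regular. By (E2) the residue is zero.

At $x\in E$, use (2). By (E2) we may replace $A$ by $A_x+A'$, with $A'$ regular and $\nabla A'=\beta$. We have $\langle A_x,\delta\alpha\rangle=0$, because $A_x$ lies in $\mathcal V_{m-1}$ and $\delta\alpha$ has values in $\mathcal V_1\subset\mathcal V_m$. Also $\delta\alpha=\nabla\delta A_x+\delta\beta$, with $\delta\beta$ regular. Hence
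$$\operatorname{Res}_x\langle A,\delta\alpha\rangle=\operatorname{Res}_x\langle A',\nabla\delta A_x\rangle=-\operatorname{Res}_x\langle\beta,\delta A_x\rangle .$$

Both arguments on the right lie in $\mathcal V_m$, where the pairing factors through $\mathcal V_m/\mathcal V_{m-1}$. The class of $\delta A_x$ there is $\delta s$ times the class of $A_x$ in $\mathcal V_{m-1}/\mathcal V_{m-2}$. By Lemma 2.2 the residue is
$$\pm\frac{\langle\varepsilon_m,\varepsilon_m\rangle}{((2m-1)!!)^2}\operatorname{Res}_x(c_x^2\,\xi).$$
The constant is nonzero and independent of $x$. The residue theorem gives (5). ∎

**Proposition 6.2.** *The point $\sigma_s$ is a reduced point of $\operatorname{Spec}\big(R[[a]]/(\Pi^\tau)\big)[1/\tau]$.*

*Proof.* The $p$-curvature of $\sigma_s$ is nilpotent, so $\Pi^\tau(\sigma_s)=0$. Suppose that $d\Pi^\tau$ has a kernel at $\sigma_s$. Choose a vector $\delta a\in R^d\setminus\tau R^d$ in it, and let $(Q_j)$ be the corresponding variation of the oper.

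By Proposition 5.1, $(Q_j)$ reduces modulo $\tau$ to a nonzero tangent vector $(\bar Q_j)$ of $\operatorname{Op}(D,\emptyset)$. Also $\delta g_{y,j}\equiv\bar Q_j$ modulo $\tau$. Choose $j$ with $\bar Q_j\ne0$, and write $Q=Q_j$ and $m=m_j$.

By Lemma 2.1(b), $\delta\pi_j$ is a nonzero constant multiple of the Cartier image of $\langle\psi^m,\alpha_Q\rangle$. It is regular on $E$ by (2). It has poles of order at most $m$ on $D$, because $\alpha_Q$ is regular there. So it is a section of the Frobenius twist of $\Omega^{m+1}(mD)$.

This section vanishes at all $\zeta_i$ with $j(i)=j$. By the choice of these points it is zero. By (E1), $\alpha_Q$ is exact, and Lemma 6.1 provides $\Theta$.

Near $y$, the $j$-th block of the linearized equations reduces modulo $\tau$ to that of Lemma 2.3. Its inhomogeneous term is
$$\delta\tilde g_{y,j}=t_y^{m+1}\big(\bar Q(y)+O(\tau)\big).$$
Hence $\delta b_{y,j}(\pm1)=t_y^{m+1}\big((-1)^m\binom{2m}m\bar Q(y)+O(\tau)\big)$. Returning to the coordinate $z$, we get, at both points $x$ near $y$,
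$$\Theta(x)=c_x^2=t_y^{2m}\Big(4^{-m}\tbinom{2m}m^2\,\bar Q(y)^2+O(\tau)\Big)dz^2. \tag{6}$$
The binomial coefficient is nonzero because $2m<p$.

The set $Y'$ has more points than $\bar Q$ has zeros. So (6) shows that $\Theta\neq0$ and that its valuation $n$ in $H^0(\Omega^2(D))\otimes K$ satisfies $n\le2mh$.

The reduction of $\tau^{-n}\Theta$ cannot vanish on all of $Y''$. At a point of $Y''$ where it does not vanish, (6) gives $n\ge2m(h+1)$. This is a contradiction. ∎

## 7. Proofs of the theorems

**Proposition 7.1.** *For $D$ as in Section 4, the stack $X_D$ is $F$-split.*

*Proof.* By Proposition 6.2, $K$ is a direct factor of $\big(R[[a]]/(\Pi^\tau)\big)[1/\tau]$. So some polynomial in $a$ has nonzero trace on this algebra. By Proposition 5.1 it has nonzero trace on $\mathcal M_0/\mathfrak m\mathcal M_0$.

The projector of $\mathcal M/\mathfrak m\mathcal M$ onto this summand is a polynomial in $a$ and $b$. Thus some $T\in K[a,b]$ acts on $F_*\mathcal W$ over $X_K$ with nonzero trace at $o$.

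All $\pi_j(\zeta)$ act by zero on $\mathcal W$. By Lemma 2.1(a), the endomorphism $T$ is therefore algebraic over $K$. Since $X_K$ is geometrically integral, $\operatorname{tr}T$ is constant, and so lies in $K^\times$.

Local functions $\phi$ on $X$ act on $F_*\mathcal W$ by multiplication. The map
$$\phi\longmapsto\operatorname{tr}(T\circ\phi)/\operatorname{tr}T$$
is $\mathcal O_{X^{(1)}}$-linear from $F_*\mathcal O_X$ to $\mathcal O_{X^{(1)}}\otimes_kK$, and sends $1$ to $1$. Composing with a $k$-linear retraction $K\to k$ gives a splitting. ∎

**Proof of Theorem A.** For $D\supset D_0$, let $\mathfrak U_D\subset\mathfrak B_D$ be the preimage of $\mathfrak U$. It is a bundle over $\mathfrak U$ whose fibres are products of flag varieties. We claim that the complement of $X_D$ in $\mathfrak U_D$ has codimension at least two when $|D|$ is large.

By quasi-compactness there are bounds $n_1,n_2$ as follows. For every bundle in $\mathfrak U$, the adjoint bundle has at most $n_1$ independent sections, and each nonzero section has at most $n_2$ zeros.

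Given $n_1+n_2$ new points, choose flags at them one at a time. If a nonzero infinitesimal automorphism remains, it is nonzero at some unused point. Choose there a Borel subalgebra not containing its value. After at most $n_1$ steps no infinitesimal automorphism remains. So the bad choices of flags at these points form a proper closed subset. Two disjoint such sets of points prove the claim.

Choose $D$ satisfying the claim and Lemmas 4.1 and 4.2. The direct image of $\mathcal O$ under $X_D\cap\mathfrak U_D\to M$ is then $\mathcal O_M$. The splitting of Proposition 7.1 pushes forward to a splitting of $M$. ∎

**Proof of Theorem B.** Here $G=\mathrm{SL}_n$ and $h=n$. In the presence of a full flag, elementary modifications and twists by line bundles identify the stacks attached to different determinants. So the proof of Theorem A applies to every fixed determinant.

Take $D\supset D_0$ large. Let $M_c$ be the moduli space with full flags on $D$ and the canonical weights $0,\frac1n,\dots,\frac{n-1}n$. We use the following facts from [SZ2, Theorem 2.6, Proposition 2.7, Lemma 2.11 and their proofs], restricted to fixed determinant.

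* The nonstable loci in $\mathfrak B_D$ and in $M_c$ have codimension at least two.
* The anticanonical sheaf of $M_c$ is an ample line bundle.
* Polystable objects have linearly reductive stabilizers. So, by the slice theorem, $M_c$ is étale locally a linearly reductive quotient of a smooth variety, and is strongly $F$-regular.

By Theorem A, $M_c$ has a splitting. It is given by a section of $\omega^{1-p}$, whose divisor $\Delta$ is ample. The map $\mathcal O\to F_*\mathcal O(\Delta)$ then splits [BK, Theorem 1.4.10]. Smith's criterion [Sm, Theorem 3.10] says that a projective variety split along an ample divisor with strongly $F$-regular complement is globally $F$-regular. So $M_c$ is globally $F$-regular.

Let $M_c'\subset M_c$ be the open set of stable objects whose underlying parabolic bundle is semistable for the weights defining $M$. By the codimension estimate, the direct image of $\mathcal O$ under $M_c'\to M$ is $\mathcal O_M$. Global $F$-regularity passes to open subsets and along such morphisms. So $M$ is globally $F$-regular. The vanishing for nef line bundles follows from [Sm, §4].

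Finally, suppose $M$ has a stable point. Refine the flags to full flags, adding a marked point if there is none, and perturb the weights slightly to generic ones. Lift all data to $\Lambda$. Semistability now equals stability, so the resulting moduli space $\tilde M$ is smooth and projective over $\Lambda$.

Each geometric fibre of $\tilde M$ maps properly onto the corresponding normal variety $M$, with flag varieties as general fibres. Hence the direct image of $\mathcal O$ is $\mathcal O$. A theta bundle on $M$ pulls back to a determinant line bundle on $\tilde M$, which is defined over $\Lambda$ and nef on $\tilde M_k$.

By the first part, this bundle has no higher cohomology on $\tilde M_k$. By cohomology and base change, its spaces of sections on the two fibres have the same dimension. ∎

## References

[ATV] T. Arakawa, L. Topley, J. Villarreal, *The centre of the modular affine vertex algebra*, preprint (2023).

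[BD] A. Beilinson, V. Drinfeld, *Quantization of Hitchin's integrable system and Hecke eigensheaves*, preprint.

[BK] M. Brion, S. Kumar, *Frobenius splitting methods in geometry and representation theory*, Birkhäuser, 2005.

[BMR] R. Bezrukavnikov, I. Mirković, D. Rumynin, *Localization of modules for a semisimple Lie algebra in prime characteristic*, Ann. of Math. 167 (2008).

[BT] R. Bezrukavnikov, R. Travkin, *Quantization of Hitchin integrable system via positive characteristic*, with an appendix by R. Bezrukavnikov, T.-H. Chen and X. Zhu, arXiv:1603.01327.

[DL] G. Dhillon, I. Losev, *Affine Harish-Chandra center in positive characteristic*, arXiv:2609.23560.

[Fa] G. Faltings, *Algebraic loop groups and moduli spaces of bundles*, J. Eur. Math. Soc. 5 (2003).

[FFR] B. Feigin, E. Frenkel, N. Reshetikhin, *Gaudin model, Bethe ansatz and critical level*, Comm. Math. Phys. 166 (1994).

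[FG] E. Frenkel, D. Gaitsgory, *Weyl modules and opers without monodromy*, arXiv:0706.3725.

[Fr1] E. Frenkel, *Lectures on Wakimoto modules, opers and the center at the critical level*, arXiv:math/0210029.

[Fr2] E. Frenkel, *Gaudin model and opers*, arXiv:math/0407524.

[Fu] W. Fulton, *Hurwitz schemes and irreducibility of moduli of algebraic curves*, Ann. of Math. 90 (1969).

[L] J. Lourenço, *Grassmanniennes affines tordues sur les entiers*, arXiv preprint (2019).

[Mo] S. Mochizuki, *A theory of ordinary p-adic curves*, Publ. RIMS 32 (1996).

[MR] V. B. Mehta, T. R. Ramadas, *Moduli of vector bundles, Frobenius splitting, and invariant theory*, Ann. of Math. 144 (1996), 269–313.

[Sm] K. E. Smith, *Globally F-regular varieties: applications to vanishing theorems for quotients of Fano varieties*, Michigan Math. J. 48 (2000).

[SZ1] X. Sun, M. Zhou, *Globally F-regular type of moduli spaces*, arXiv:2001.11640.

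[SZ2] X. Sun, M. Zhou, *Frobenius splitting of moduli spaces of parabolic bundles*, arXiv:2305.09135.

[WW] J. Wang, X. Wen, *On the moduli spaces of parabolic symplectic/orthogonal bundles on curves*, arXiv:2101.02383.

[Zh] X. Zhu, *Frenkel–Gross' irregular connection and Heinloth–Ngô–Yun's are the same*, arXiv:1210.2680.
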